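\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\xic}{\xi_{\mathrm{crit}}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Quantitative strong confluence of geodesics for the Liouville quantum gravity metric in all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

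\begin{document}
\maketitle

\begin{abstract}
Let $D_h$ be the Liouville quantum gravity metric with any parameter $\xi>0$, whether subcritical, critical or supercritical. We prove confluence statements which hold for all $D_h$-geodesics at once. With superpolynomially high probability, two geodesics in a bounded region which are $\ep$-close in the Euclidean Hausdorff distance coincide except within distance $\ep^{1-o(1)}$ of their endpoints. Moreover, once their ends are trimmed at scale $\ep$, all geodesics in the region are segments of at most $\ep^{-4-o(1)}$ geodesics. In the subcritical phase we also obtain the optimal exponent $1-o(1)$ with distances measured by $D_h$, as conjectured by Bhatia and Kavvadias (2025). In the critical and supercritical phases, confluence was previously known for geodesics from a fixed point (Ding--Gwynne, 2021). We extend confluence across metric annuli to all centers and all geodesics, and we show that the number of geodesics between two points is bounded by a deterministic constant.
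\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Liouville quantum gravity (LQG), which goes back to Polyakov~\cite{polyakov}, describes random surfaces whose geometry is given by the exponential of a Gaussian free field (GFF) $h$. The associated distance function is the \emph{LQG metric} $D_h$. It depends on a parameter $\xi>0$ and is obtained by weighting Euclidean length by a regularization of $e^{\xi h}$, rescaling, and removing the regularization~\cite{dddf,gm-unique,dg-tight,dg-unique}. See~\cite{ddg} for a survey.

Each $\xi$ determines an exponent $Q=Q(\xi)>0$, and the model has matter central charge $25-6Q^2$. There is a value $\xic\approx 0.41$ at which $Q=2$. In the \emph{subcritical} phase $\xi<\xic$ we have $Q=2/\gamma+\gamma/2$ with $\gamma\in(0,2)$, and $D_h$ is locally bi-H\"older with respect to the Euclidean metric. In the \emph{supercritical} phase $\xi>\xic$ there is a dense set of \emph{singular points}, which are at infinite distance from all other points, and closed metric balls are not $D_h$-compact~\cite{dg-tight,pfeffer}.

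Geodesics of $D_h$ tend to merge, a phenomenon called \emph{confluence}. It was found by Le Gall~\cite{legall} for the Brownian map, which corresponds to $\gamma=\sqrt{8/3}$. Gwynne and Miller~\cite{gm-conf} proved it for subcritical LQG (see~\cite{gps,gwynne} for refinements), and Ding and Gwynne~\cite[Theorems 1.6 and 1.7]{dg-conf} proved it for every $\xi>0$. Their theorems say that the geodesics from $0$ which leave a filled metric ball share an initial segment, and that the leftmost geodesics from $0$ enter a metric annulus at only finitely many points if they go on to cross it. These results depend on the starting point being fixed in advance.

\emph{Strong confluence} refers to statements which cover all geodesics, including those with exceptional endpoints. Miller and Qian~\cite[Theorem 1.1]{mq-strong} showed that two geodesics of the Brownian map at Hausdorff distance $\ep$ agree outside the $\ep^{1-o(1)}$-neighborhoods of their endpoints. For $\gamma\in(0,2)$, Bhatia and Kavvadias~\cite[Theorem 2]{bk} proved a qualitative version: if geodesics $P_n$ converge to a geodesic $P$, then they eventually agree with $P$ away from its endpoints. See~\cite{bk2} for applications. In~\cite[Remark 3]{bk} they state that they expect the Miller--Qian exponent for all $\gamma\in(0,2)$, but that it seems out of reach of their method. We are not aware of any strong confluence result for $\xi\geq\xic$.

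In this paper we prove strong confluence, with the optimal exponent, for every $\xi>0$. The proof does not take any earlier confluence theorem as an input.

\subsection{Strong confluence of geodesics}

Let $h$ be a whole-plane GFF with average zero on the unit circle, and let $D_h$ be the LQG metric with parameter $\xi>0$. A \emph{geodesic} is a $D_h$-geodesic of finite, positive length, parametrized by length. We often identify a path with its range. We write $B_r(X)$ for the open Euclidean $r$-neighborhood of a point or set $X$.

\begin{defn}
Let $P:[0,T]\to\BB C$ be a geodesic and let $\ep>0$. Let $s$ be the first time with $|P(s)-P(0)|=\ep$ and let $t$ be the last time with $|P(t)-P(T)|=\ep$. The \emph{$\ep$-core} of $P$ is $P([s,t])$ if these times exist and $s\le t$. Otherwise it is empty.
\end{defn}

The $\ep$-core contains every point of $P$ at Euclidean distance at least $\ep$ from both endpoints. Our main result is the following.

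\begin{thm}[Strong confluence]\label{thm-main}
Let $\xi>0$, $R>0$ and $u\in(0,1)$. With probability $1-O(\ep^M)$ as $\ep\to0$, for every $M>0$, the following are true.
\begin{enumerate}[(a)]
\item There is a collection of at most $\ep^{-4-u}$ geodesics such that the $\ep$-core of every geodesic with endpoints in $B_R(0)$ is contained in one of them.
\item If $P$ is a geodesic with endpoints in $B_R(0)$ and $P'$ is a geodesic with $P\subset B_\ep(P')$, then $P'$ contains the $\ep^{1-u}$-core of $P$.
\end{enumerate}
\end{thm}

In the subcritical phase we can also measure closeness with $D_h$. This proves the conjecture in~\cite[Remark 3]{bk}.

\begin{thm}[Strong confluence in the LQG distance]\label{thm-sub}
Let $\xi<\xic$, $R>0$ and $u\in(0,1)$. Almost surely, the following holds for all small enough $\ep>0$. Let $P:[0,T]\to\BB C$ be a geodesic with endpoints in $B_R(0)$ and $T\geq2\ep^{1-u}$. If $P'$ is a geodesic which passes within $D_h$-distance $\ep$ of every point of $P$, then
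\[
P\big([\ep^{1-u},T-\ep^{1-u}]\big)\subset P' .
\]
\end{thm}

In neither theorem can $1-u$ be replaced by an exponent greater than $1$, as one sees by letting $P'$ be $P$ with its ends removed.

\subsection{Confluence at every point}

Write $\mcl B_s(x)=\{w:D_h(x,w)\le s\}$. For $y\in\BB C\cup\{\infty\}$ and $0<s<D_h(x,y)$, the \emph{filled metric ball} $\mcl B_s^{y,\bullet}(x)$ consists of $\mcl B_s(x)$ and all points which it separates from $y$. Here $D_h(x,\infty)=\infty$, and boundaries are taken in the Euclidean topology.

\begin{thm}[Confluence from all starting points]\label{thm-every}
For each $\xi>0$ there is a deterministic $N\in\BB N$ such that a.s.\ the following hold for all non-singular $x\in\BB C$, all $y\in\BB C\cup\{\infty\}$ and all $s\in(0,D_h(x,y))$.
\begin{enumerate}[(a)]
\item For each $t\in(0,s)$, the geodesics from $x$ to $\bdy\mcl B_s^{y,\bullet}(x)$ have only finitely many distinct restrictions to $[0,t]$.
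\item For all small enough $t>0$, they have at most $N$ distinct restrictions to $[0,t]$.
\item There are at most $N^2$ geodesics from $x$ to any given point of $\BB C$.
\end{enumerate}
\end{thm}

Theorem 1.7 of~\cite{dg-conf} is part (a) with $x=0$ and $y=\infty$, restricted to leftmost geodesics. Part (b) is the counterpart for arbitrary points of~\cite[Theorem 1.6]{dg-conf}, which gives a single restriction when $x=0$ and $y=\infty$. A single restriction is not possible for all $x$, since $x$ may lie in the interior of a geodesic. Our proof does not give an explicit value of $N$.

\begin{thm}[Interiors of geodesics]\label{thm-interior}
Let $\xi>0$. Almost surely, the following hold for every geodesic $P:[0,T]\to\BB C$ and all $0<s'<s<t<t'<T$.
\begin{enumerate}[(a)]
\item $P|_{[s,t]}$ is the only geodesic from $P(s)$ to $P(t)$.
\item There is $r>0$ such that every geodesic from a point of $B_r(P(s'))$ to a point of $B_r(P(t'))$ contains $P([s,t])$.
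\end{enumerate}
In particular, the union of all geodesics minus their endpoints is covered by the geodesics between points of $\BB Q^2$, and it has Hausdorff dimension one with respect to $D_h$.
\end{thm}

For $\xi<\xic$, Theorem~\ref{thm-interior} is due to Bhatia and Kavvadias~\cite[Propositions 4--6]{bk}, who also give applications to geodesic stars and networks. In the same phase, a deterministic bound on the number of geodesics between two points is due to Gwynne~\cite{gwynne}. We therefore claim Theorems~\ref{thm-every} and~\ref{thm-interior} as new only for $\xi\geq\xic$.

\subsection{Outline}

Section~\ref{sec-prelim} lists the known facts that we use. The central step of the paper is a contraction estimate (Proposition~\ref{prop-contract}): two geodesics which are $\ep$-close near both of their ends are $\ep^2$-close in the middle. Iterating it shows that they coincide in the middle.

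The contraction estimate has two ingredients. The first, in Section~\ref{sec-near}, is that two fixed points are unlikely to be joined by several well-separated paths of nearly minimal length. The second, in Section~\ref{sec-compete}, concerns two metric balls which grow in competition: it is superpolynomially unlikely that geodesics belonging to the two competitors run side by side. In Section~\ref{sec-merge} we deduce that moving the endpoints of a geodesic by $\ep$ changes the distances to all points near its middle by the same constant, up to an error which is an arbitrarily high power of $\ep$. So we may move the endpoints to a lattice of polynomial size, where the first ingredient and a union bound apply. In Section~\ref{sec-proofs} we apply the resulting qualitative confluence statement in many concentric annuli, which yields the optimal exponents.

Several ideas come from earlier work. Lemma~\ref{lem-net} adapts~\cite[Lemma 3.6]{dg-conf}. The bump function argument in Lemma~\ref{lem-ladder} follows~\cite{mq-sle,gwynne} and resembles the isolation lemma of~\cite{mvv}. Blocking geodesics by a short ``shield'' in the unexplored region is the method of~\cite{gm-conf,dg-conf}, which we implement by a Cameron--Martin comparison in the spirit of~\cite{gm-unique,dg-unique}. Differences of two distance functions were related to disjoint geodesics in~\cite{bgh21,bgh22} for the directed landscape, and in~\cite{bgh26} for LQG. Passing from intersections of geodesics to overlaps by means of uniqueness is as in~\cite{akm,mq-strong,bk}.

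\section{Preliminaries}\label{sec-prelim}

\subsection{Notational conventions}

We abbreviate $D=D_h$ and write $\len$ for $D$-length. Topological terms and $\dist$ refer to the Euclidean metric. A path whose length we use is understood to be $D$-continuous. The internal metric $D(\cdot,\cdot;U)$ is the infimum of the lengths of paths in $U$. We write $\BB A_{r,r'}(z)$ for the open annulus with center $z$ and radii $r<r'$. A \emph{loop around} an annulus is a loop in it which separates its two boundary circles.

A \emph{dyadic} number is one of the form $2^{-n}$ with $n\in\BB N$. A probability is \emph{superpolynomially small} in $\delta$ if it is $O(\delta^M)$ for every $M$. Events which assert the existence of paths are analytic, and we work throughout with completed $\sigma$-algebras.

For non-singular $x,y$, the \emph{excess} of a point $w$ is
\[
e_{x,y}(w):=D(x,w)+D(w,y)-D(x,y)\geq0 .
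\]
If $P$ is a geodesic from $x$ to $y$, we put $e_P=e_{x,y}$. The triangle inequality gives the following facts.
\begin{enumerate}[(E1)]
\item If $\wt P$ is a segment of a geodesic $P$, then $e_P\le e_{\wt P}$.
\item If $w$ lies on a path from $x'$ to $y'$ of length at most $D(x,y)+\alpha$, then $e_{x,y}(w)\le\alpha+D(x,x')+D(y,y')$.
\item If a loop $\pi$ separates $w$ from both $x$ and $y$, then $2D(w,\pi)\le\len(\pi)+e_{x,y}(w)$.
\end{enumerate}
For (E3), stop the geodesics from $x$ to $w$ and from $y$ to $w$ when they hit $\pi$, and join them along $\pi$.

\subsection{The LQG metric}

By~\cite{gm-unique,dg-unique}, the LQG metric with parameter $\xi$ is unique up to a deterministic factor. It is the same object as the weak LQG metric of~\cite{pfeffer,dg-conf}; see~\cite[Remark 2.5]{dg-conf}. It is a lower semicontinuous length metric with values in $[0,\infty]$, it is a measurable function of $h$, and it has the following properties.
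\begin{enumerate}[I.]
\item \textbf{Locality.} For each deterministic open set $U$, the metric $D_h(\cdot,\cdot;U)$ is determined by $h|_U$.
\item \textbf{Weyl scaling.} Almost surely, for all continuous $f$, a path $P$ parametrized by $D_h$-length has $D_{h+f}$-length $\int e^{\xi f(P(t))}\,dt$.
\item \textbf{Coordinate change.} For fixed $r>0$ and $z\in\BB C$, a.s.\ $D_h(r\cdot+z,r\cdot+z)=D_{h(r\cdot+z)+Q\log r}$.
\end{enumerate}
Let $h_r(z)$ be the average of $h$ on $\bdy B_r(z)$. Properties II and III imply that
\begin{equation}\label{eqn-scale}
r^{-\xi Q}e^{-\xi h_r(z)}D_h(r\cdot+z,r\cdot+z)\quad\text{has the same law as}\quad D_h .
\end{equation}
We also use the Cameron--Martin formula. If $f$ is a deterministic smooth function with compact support in $B_1(0)$, and $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product, then for each event $E$,
\begin{equation}\label{eqn-cm}
\BB P[h\in E]=\BB E\Big[\mathbf 1_{\{h+f\in E\}}\exp\big(-(h,f)_\nabla-\tfrac12(f,f)_\nabla\big)\Big].
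\end{equation}
For fields viewed modulo additive constant, this holds for every smooth compactly supported $f$.

\subsection{Results from prior work}

The next lemma collects~\cite[Propositions 1.12 and 1.13 and Lemma 3.12]{pfeffer}.

\begin{lem}[\cite{pfeffer}]\label{lem-basic}
Each fixed point is a.s.\ non-singular. Almost surely, the following hold.
\begin{enumerate}[(i)]
\item Any two distinct non-singular points are joined by a geodesic.
\item Every $D$-bounded set is Euclidean bounded.
\item For each non-singular $w$ there are loops $\pi_n$, each separating a neighborhood of $w$ from $\infty$, such that $\sup_{v\in\pi_n}(|v-w|+D(v,w))\to0$.
\end{enumerate}
\end{lem}

The following is~\cite[Lemma 3.1 and Proposition 1.8]{pfeffer}, combined with~\eqref{eqn-scale}.

\begin{prop}[\cite{pfeffer}]\label{prop-dist}
Let $U$ be a connected open set and let $K_1,K_2\subset U$ be disjoint, connected and compact. Then a.s.\ $0<D(K_1,K_2;U)<\infty$. If neither $K_1$ nor $K_2$ is a singleton, then, uniformly in $r$ and $z$, the probability that
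\[
r^{-\xi Q}e^{-\xi h_r(z)}D(rK_1+z,rK_2+z;rU+z)\notin[\delta,\delta^{-1}]
\]
is superpolynomially small in $\delta$.
\end{prop}

A loop around an annulus can be assembled from two crossings of this kind. So the upper bound also holds for the infimum of the lengths of loops around an annulus of fixed aspect ratio.

Let $\mcl R=\{32^{-k}:k\in\BB N\}$. Our last input is the near-independence of the GFF across concentric annuli. It is a special case of~\cite[Lemma 3.1]{gm-local}.

\begin{lem}[\cite{gm-local}]\label{lem-iterate}
For $0<\alpha<\alpha'$ and $M>0$ there is $p_0<1$ with the following property. Suppose that each event $E_r(z)$ is determined by $h|_{\BB A_{r/2,9r}(z)}$ modulo additive constant and has probability at least $p_0$. Then, with probability $1-O(\rho^M)$ as $\rho\to0$, uniformly in $z$, the event $E_r(z)$ occurs for at least half of the radii $r\in\mcl R\cap[\rho^{\alpha'},\rho^\alpha]$.
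\end{lem}

\section{Estimates for paths of nearly minimal length}\label{sec-near}

In Section~\ref{sec-good} we record a H\"older estimate and define a regularity event for annuli. In Section~\ref{sec-net} we show that points of small excess are $D$-close to lattice points. In Section~\ref{sec-ladder} we bound the probability of near-ties between paths.

\subsection{H\"older continuity and good annuli}\label{sec-good}

We need the H\"older estimate of~\cite[Proposition 3.8]{pfeffer} with an arbitrarily good polynomial error.

\begin{lem}\label{lem-holder}
For each $M>0$ there is $\theta>0$ such that for each $R>0$, the following holds with probability $1-O(\delta^M)$. If $w\in B_R(0)$ and $D(w,w')\le\delta$, then $|w-w'|\le\delta^\theta$.
\end{lem}
\begin{proof}
Let $r=\delta^\theta/4$. If $|w-w'|>4r$, then every path from $w$ to $w'$ crosses $\BB A_{r,2r}(z)$, where $z$ is a point of $r\BB Z^2$ nearest to $w$. By Proposition~\ref{prop-dist}, outside an event of superpolynomially small probability, the distance across each of these $O(\delta^{-2\theta})$ annuli is at least $r^{\xi Q+1}e^{\xi h_r(z)}$. The variable $h_r(z)$ is centered Gaussian with variance $\log r^{-1}+O(1)$. So for small $\theta$,
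\[
\BB P\big[r^{\xi Q+1}e^{\xi h_r(z)}\le\delta\big]\le\delta^{(1-\theta(\xi Q+1))^2/(2\xi^2\theta)+o(1)} .
\]
The exponent tends to $\infty$ as $\theta\to0$, so a union bound completes the proof.
\end{proof}

By the Borel--Cantelli lemma, for every large enough deterministic $b$, a.s.\ for each $R>0$,
\begin{equation}\label{eqn-holder}
|w-w'|\le D(w,w')^{1/b}\quad\text{whenever $w\in B_R(0)$ and $D(w,w')$ is small enough.}
\end{equation}
The threshold for ``small enough'' is random and depends on $R$, but not on $w$ or $w'$.

Let $\Lambda_r(z)$ be the $D$-distance between the boundary circles of $\BB A_{r,2r}(z)$. For $A\geq1$, we call the radius $r$ \emph{$A$-good for $z$} if there is a loop $\pi$ around $\BB A_{3r,4r}(z)$ with the following properties, in which $d=D(\cdot,\cdot;\BB A_{2r,5r}(z))$.
\begin{enumerate}[(G1)]
\item $\len(\pi)\le A\Lambda_r(z)$ and $d(z+3r,\pi)\le A\Lambda_r(z)$.
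\item There is a finite family of loops which contains, for each $v\in\pi$, a loop $\pi_v\subset B_r(v)$ that separates $B_{r/A}(v)$ from $\infty$ and satisfies $d(v,v')\le\Lambda_r(z)/4$ for all $v'\in\pi_v$.
\end{enumerate}

\begin{lem}\label{lem-good}
The event that $r$ is $A$-good for $z$ is determined by $h|_{\BB A_{r/2,9r}(z)}$ modulo additive constant. Its probability does not depend on $r$ or $z$, and tends to $1$ as $A\to\infty$.
\end{lem}
\begin{proof}
Locality, Weyl scaling and~\eqref{eqn-scale} give everything except the limit. The event increases with $A$, so it is enough to show that a.s.\ it holds for some $A$. By Proposition~\ref{prop-dist}, $\Lambda:=\Lambda_r(z)$ is positive, there is a loop $\pi$ of finite length around $\BB A_{3r,4r}(z)$, and $d(z+3r,\pi)\le d(z+3r,\bdy B_{4r}(z))<\infty$. This gives (G1).

Each $v_0\in\pi$ is non-singular. By Lemma~\ref{lem-basic}(iii), some loop in $B_{r/2}(v_0)$ separates a disk centered at $v_0$ from $\infty$ and stays within $d$-distance $\Lambda/8$ of $v_0$. Here we use~\eqref{eqn-holder} to see that short geodesics from $v_0$ stay in $\BB A_{2r,5r}(z)$. For large $A$, the same loop can serve as $\pi_v$ for all $v$ in a short arc of $\pi$ around $v_0$. Finitely many such arcs cover $\pi$, which gives (G2).
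\end{proof}

\subsection{Approximation by lattice points}\label{sec-net}

For $\kappa>0$ and $\alpha\geq0$, let
\[
\mcl T_\kappa(\alpha):=\big\{w\in B_{1/2}(0): e_{x,y}(w)\le\alpha\text{ for some non-singular }x,y\notin B_\kappa(w)\big\}.
\]
When $\xi>\xic$, the metric $D$ is not Euclidean continuous. The next lemma shows that it nevertheless obeys a H\"older upper bound on these sets.

\begin{lem}\label{lem-net}
Let $b$ be a large enough deterministic integer, and put $\mcl G_\delta:=(\delta^b\BB Z^2)\cap B_1(0)$. Almost surely, for each $\kappa>0$ and all small enough dyadic $\delta$, the following hold.
\begin{enumerate}[(i)]
\item Each point of $\mcl T_\kappa(\delta^2)$ is within $D$-distance $\delta$ of a point of $\mcl G_\delta$.
\item If $w,w'\in\mcl T_\kappa(\delta^2)$ and $|w-w'|\le\delta^b$, then $D(w,w')\le\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemmas~\ref{lem-iterate} and~\ref{lem-good}, a union bound and the Borel--Cantelli lemma, there are deterministic $A>1$ and $c>0$ with the following property. Almost surely, for all small dyadic $\rho$, each $z\in(\rho\BB Z^2)\cap B_1(0)$ has $A$-good radii $r_1<\dots<r_n$ in $\mcl R\cap[\rho^{2/3},\rho^{1/2}]$, with $n\geq c\log\rho^{-1}$. Take $\rho=\delta^b$. We will show that
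\begin{equation}\label{eqn-net}
D(w,z+3r_1)\le\delta/2\quad\text{for all $w\in\mcl T_\kappa(\delta^2)$ with $|w-z|\le2\rho$.}
\end{equation}
If such a $w$ exists then $z+3r_1\in\mcl G_\delta$, so~\eqref{eqn-net} implies both assertions.

Let $\pi_i$ be the loop associated with $r_i$, and put $d_i=D(w,\pi_i)$ and $d_0=0$. A path from $w$ to $\pi_i$ must hit $\pi_{i-1}$ (if $i\geq2$) and afterwards cross $\BB A_{r_i,2r_i}(z)$. Hence $\Lambda_{r_i}(z)\le d_i-d_{i-1}$. For small $\delta$ all of the loops lie in $B_{\kappa/8}(w)$, so (E3) and (G1) give
\begin{equation}\label{eqn-growth}
2d_i\le A(d_i-d_{i-1})+\delta^2 .
\end{equation}

Next, $d_n$ is at most a random constant $L_\kappa$ which does not depend on $w$ or $\delta$. Indeed, cover $B_{1/2}(0)$ by finitely many disks of radius $\kappa/8$. For each disk, fix a loop of finite length around the concentric annulus with radii $\kappa/4$ and $\kappa/2$. The loop belonging to a disk which contains $w$ surrounds $\pi_n$, and (E3) bounds its distance from $w$.

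Suppose that $d_1>\delta^2$. Then~\eqref{eqn-growth} gives $d_{i-1}\le(1-1/A)d_i$ for every $i$, so $d_1\le L_\kappa(1-1/A)^{n-1}$. Since $n\geq cb\log\delta^{-1}$, this is less than $\delta^2$ if $b$ is large and $\delta$ is small, a contradiction. Thus $\Lambda_{r_1}(z)\le d_1\le\delta^2$, and (G1) gives $D(w,z+3r_1)\le(1+2A)\delta^2\le\delta/2$.
\end{proof}

From now on we fix an integer $b\geq2$ for which both~\eqref{eqn-holder} and Lemma~\ref{lem-net} hold. The sets $\mcl G_\delta$ increase as the dyadic number $\delta$ decreases, and $\#\mcl G_\delta=O(\delta^{-2b})$.

\subsection{Near-ties are unlikely}\label{sec-ladder}

\begin{defn}\label{def-ladder}
A \emph{$(\rho,\alpha)$-ladder of height $k$} from $x$ to $y$ consists of paths $Q_0,\dots,Q_k$ from $x$ to $y$, each of length at most $D(x,y)+\alpha$, and points $w_1,\dots,w_k\in B_{1/2}(0)$, such that for each $j$:
\begin{enumerate}[(i)]
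\item $w_j\in Q_{j-1}$, and $\dist(w_j,Q_i)\geq\rho$ for all $i\geq j$;
\item $D(w_j,\bdy B_{\rho/10}(w_j))\geq\rho^{b+1}$.
\end{enumerate}
\end{defn}

By~\eqref{eqn-holder}, a.s.\ condition (ii) is automatic for all small enough $\rho$.

\begin{lem}\label{lem-ladder}
There is a constant $C$ such that for all $x,y\in\BB C$, $\rho\in(0,1/2)$, $\alpha>0$ and $k\in\BB N$, the probability that there is a $(\rho,\alpha)$-ladder of height $k$ from $x$ to $y$ is at most $(C\alpha\rho^{-b-3})^k$.
\end{lem}
\begin{proof}
Let $m=\rho^{b+1}$. We may assume that $\alpha\le m/4$. Given a ladder, let $z_j$ be a point of $\frac\rho{10}\BB Z^2$ nearest to $w_j$. By (i), the closed disks $O_j=\ol{B_{\rho/3}(z_j)}$ are disjoint, and $Q_j$ avoids $O_1\cup\dots\cup O_j$. There are at most $(C\rho^{-2})^k$ choices of $z_1,\dots,z_k$. We fix one of them.

Let $d_j$ be the infimum of the lengths of paths from $x$ to $y$ which avoid $O_1\cup\dots\cup O_j$, so that $d_0=D(x,y)$ and $d_{j-1}\le d_j$. Let $E_j$ be the event that $d_j\le d_{j-1}+\alpha<\infty$ and that some path from $x$ to $y$ avoids $O_1\cup\dots\cup O_{j-1}$, has length at most $d_{j-1}+\alpha$, and spends length at least $m$ in $B_{\rho/5}(z_j)$. If there is a ladder with the given $z_j$'s, then the paths $Q_j$ and $Q_{j-1}$ show that $E_j$ occurs for every $j$.

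Let $\phi_j$ be a translated and scaled copy of a fixed smooth function with values in $[0,1]$, which equals $1$ on $B_{\rho/5}(z_j)$ and is supported in $O_j$. The $\phi_j$ are orthogonal for the Dirichlet inner product, and their Dirichlet energy does not depend on $\rho$. So $h=h^\perp+\sum_jX_j\phi_j$, where the $X_j$ are Gaussian with a fixed variance and $h^\perp,X_1,\dots,X_k$ are independent. By Weyl scaling, $E_j$ does not depend on $X_1,\dots,X_{j-1}$, and $d_j$ does not depend on $X_j$.

Fix all variables other than $X_j$, and suppose that $E_j$ occurs at two values $\tau'<\tau$ of $X_j$. Consider the path provided by $E_j$ at the value $\tau$. At the value $\tau'$ its length is at most
\[
d_j+\alpha-m\big(1-e^{-\xi(\tau-\tau')}\big).
\]
This length is also at least $d_j-\alpha$, because $E_j$ occurs at $\tau'$. Hence $\tau-\tau'\le4\alpha/(\xi m)$. So the conditional probability of $E_j$ given the other variables is $O(\alpha/m)$. Integrating out $X_1,\dots,X_k$ in this order gives $\BB P[\bigcap_jE_j]\le(C\alpha/m)^k$. Now sum over $z_1,\dots,z_k$.
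\end{proof}

\section{Competing geodesics do not run side by side}\label{sec-compete}

In this section $q,q',y\in\BB C$ and $a\in\BB R$ are deterministic. Define
\[
F(w):=\min\{D(q,w),\,D(q',w)+a\},\qquad \mcl K_t:=\{F\le t\}=\mcl B_t(q)\cup\mcl B_{t-a}(q') .
\]
The function $F$ is $1$-Lipschitz for $D$, and $\mcl K_t$ is Euclidean compact. We call $w$ \emph{red} if $D(q,w)<D(q',w)+a$, and \emph{blue} if the opposite strict inequality holds. By the triangle inequality, a geodesic from $q$ to a red point consists of red points, and a geodesic from $q'$ to a blue point consists of blue points. We call these \emph{red} and \emph{blue geodesics}. The function $F$ increases at unit speed along them, and we parametrize them by the value of $F$.

For small $\delta>0$, put
\begin{equation}\label{eqn-ell}
\lambda:=\log\delta^{-1},\qquad\ell=\ell(\delta):=\exp(-\lambda^{3/4}) .
\end{equation}
As $\delta\to0$, the number $\ell$ tends to zero more slowly than any power of $\delta$. Let $H_\delta(q,q',a,y)$ be the event that there are a red geodesic $P$ and a blue geodesic $P'$, whose domains contain $[\ell^2/2,\ell]$, such that
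\begin{enumerate}[(H1)]
\item $P(t)\in B_{1/2}(0)$ and $D(P(t),P'(t))\le12\delta$ for all $t\in[\ell^2/2,\ell]$;
\item $|P(t+\ell^2)-P(t)|\geq\ell^{3b}$ for all $t\in[\ell^2,\ell/2]$;
\item $D(P(\ell),y)\le\ell/4$.
\end{enumerate}
The purpose of this section is to prove the following estimate.

\begin{prop}\label{prop-compete}
The probability of $H_\delta(q,q',a,y)$ is superpolynomially small in $\delta$, uniformly in $q,q',a,y$.
\end{prop}

The reason is as follows. On this event, $P(t)$ always lies at a place where the two colors meet on the part of $\bdy\mcl K_t$ which faces $y$. By planarity there are essentially only two such places. At each of about $1/\ell$ times, we can block both of them by changing the field outside $\mcl K_t$.

\subsection{The two colors meet in at most two places}

\begin{defn}
A point $w\in B_{1/2}(0)$ with $F(w)=t$ is a \emph{$t$-tip} if
\begin{enumerate}[(i)]
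\item some Euclidean continuous path from $w$ to $y$ meets $\mcl K_t$ only at $w$; and
\item some path in $\mcl K_t$ starts at $w$, has length at most $24\delta$, and contains a red point and a blue point.
\end{enumerate}
\end{defn}

If there is a $t$-tip, then $\mcl K_t$ is connected, since the path in (ii) joins the two balls which make up $\mcl K_t$.

\begin{lem}\label{lem-tips}
Among any three $t$-tips, there are two at $D$-distance at most $72\delta$.
\end{lem}
\begin{proof}
We use the van Kampen--Hanani--Tutte theorem~\cite{vk,tutte}: for any continuous map from the complete bipartite graph $K_{3,3}$ to the plane, there are two edges with no common vertex whose images intersect.

Suppose that $w_1,w_2,w_3$ are $t$-tips at mutual distance greater than $72\delta$. Let $\sigma_i$ be the path from (ii) for $w_i$, and let $u_i,v_i\in\sigma_i$ be red and blue, respectively. Join $q$ to $w_i$ by a red geodesic to $u_i$ followed by part of $\sigma_i$. Join $q'$ to $w_i$ by a blue geodesic to $v_i$ followed by part of $\sigma_i$. These six paths lie in $\mcl K_t$. Join $y$ to $w_i$ by the path from (i).

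Let $i\ne j$. The paths $\sigma_i$ and $\sigma_j$ are disjoint. We have $F\geq t-24\delta$ on $\sigma_j$. So a point of $\sigma_j$ which lies on the geodesic to $u_i$ would be within distance $24\delta$ of $u_i$, and this would force $D(w_i,w_j)\le72\delta$. Thus $\sigma_j$ misses the geodesic to $u_i$, and likewise the geodesic to $v_i$. Red and blue geodesics are disjoint. Finally, the path from $y$ to $w_j$ meets $\mcl K_t$ only at $w_j\in\sigma_j$. We have drawn $K_{3,3}$ so that edges with no common vertex are disjoint, which is impossible.
\end{proof}

\begin{lem}\label{lem-past}
Let $f$ be a deterministic smooth function with compact support in $B_1(0)$. Almost surely, if $\mcl K_t$ is disjoint from the support of $f$, then replacing $h$ by $h+f$ does not change $\mcl K_t$, the values of $F$ and the colors on $\mcl K_t$, the lengths of paths in $\mcl K_t$, or the set of $t'$-tips for any $t'\le t$.
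\end{lem}
\begin{proof}
A path from $q$ has $D_h$-length greater than $t$ by the time it first reaches the support of $f$. Up to that time its lengths for $D_h$ and $D_{h+f}$ agree. So the paths from $q$ of length at most $t$ are the same for the two metrics. Geodesics exist for both metrics, by absolute continuity. Hence $\mcl B_t(q)$ and the restriction of $D(q,\cdot)$ to it are unchanged. The same is true for $\mcl B_{t-a}(q')$ and $D(q',\cdot)$. These data determine $\mcl K_t$, together with $F$ and the colors on it. The remaining claims follow from Weyl scaling and the definition of a tip.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-compete}}

Let $n=\lfloor1/(2\ell)\rfloor$ and $t_k=k\ell^2$. Let $S_k$ be the event that there is a unit-speed path $\wt P:[t_k,t_{k+1}]\to\BB C$ which starts at a $t_k$-tip and satisfies
\[
F(\wt P(t))=t\ \text{ for all $t$},\qquad|\wt P(t_{k+1})-\wt P(t_k)|\geq\ell^{3b}.
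\]
Put $U_k=S_1\cap\dots\cap S_k$.

We first note that $H_\delta(q,q',a,y)\subset U_n$ for small $\delta$. By (H2), it suffices to check that $P(t)$ is a $t$-tip for each $t\in[\ell^2,\ell/2]$. For (i), follow $P$ up to time $\ell$ and then a geodesic to $y$; on this geodesic $F\geq3\ell/4$. For (ii), follow $P$ backward to $P(t-12\delta)$ and then a geodesic to $P'(t-12\delta)$.

Fix $M>0$. We will show that $\BB P[U_n]=O(\delta^M)$. Constants may depend on $M$, but not on $q,q',a,y$ or $k$.

\step{Step 1: a regularity event.} By Lemmas~\ref{lem-holder}, \ref{lem-good} and~\ref{lem-iterate}, we can choose $\theta>0$ and then $A\geq1$ so that, with $\rho=\delta^\theta$, the following hold with probability $1-O(\delta^M)$.
\begin{enumerate}
\item If $w\in B_1(0)$ and $D(w,w')\le72\delta$, then $|w-w'|\le\rho$.
\item Each $z\in\mcl Z:=(\rho\BB Z^2)\cap B_{2/3}(0)$ has an $A$-good radius in $\mcl R\cap[\rho^{2/3},\rho^{1/2}]$ and another in $\mcl R\cap[\rho^{1/3},\rho^{1/4}]$.
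\end{enumerate}

Given $z$ and $r$, consider the closed squares of the grid $z+\frac r{10A}\BB Z^2$ which meet $\BB A_{3r,4r}(z)$. For each union $Y$ of such squares, fix a smooth function $f_{z,r,Y}\le0$ which is supported in $B_{r/(10A)}(Y)$ and satisfies $e^{\xi f_{z,r,Y}}=1/(4A)$ on $Y$. We obtain these functions by scaling and translating one finite family, so their Dirichlet energies are bounded by a constant.

For $\mathbf z=(z_1,z_2)\in\mcl Z^2$, let $\mcl F_{\mathbf z}$ consist of the functions $f_{z_1,r_1,Y_1}$ and $f_{z_1,r_1,Y_1}+f_{z_2,r_2,Y_2}$ with $r_1,r_2\in\mcl R\cap[\rho,\rho^{1/4}]$. Then $\#\mcl F_{\mathbf z}=O(\lambda^2)$. By the Gaussian tail bound, the next condition fails with superpolynomially small probability.
\begin{enumerate}\setcounter{enumi}{2}
\item $|(h,f)_\nabla|\le\lambda^{2/3}$ for all $\mathbf z\in\mcl Z^2$ and all $f\in\mcl F_{\mathbf z}$.
\end{enumerate}
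Let $G$ be the event that all three conditions hold. Then $\BB P[G^c]=O(\delta^M)$.

\step{Step 2: choosing a perturbation.} Fix $k\in\{2,\dots,n\}$ and write $t=t_k$. Let $V_{\mathbf z}$ be the event that each of the disks $\ol{B_{2\rho}(z_1)}$ and $\ol{B_{2\rho}(z_2)}$ contains a $t$-tip, and that their union contains all $t$-tips. If $V_{\mathbf z}$ and $V_{\mathbf z'}$ both occur, then each entry of $\mathbf z'$ is within distance $4\rho$ of an entry of $\mathbf z$. Therefore
\begin{equation}\label{eqn-mult}
\sum_{\mathbf z}\mathbf 1_{V_{\mathbf z}}\le C
\end{equation}
for a universal constant $C$.

Assume that $U_k\cap G$ occurs. By Lemma~\ref{lem-tips} and condition 1, $V_{\mathbf z}$ occurs for some $\mathbf z$, possibly with $z_1=z_2$. If $|z_1-z_2|>10\rho^{1/2}$, select a good radius in $[\rho^{2/3},\rho^{1/2}]$ for each of $z_1$ and $z_2$. Otherwise, select a good radius in $[\rho^{1/3},\rho^{1/4}]$ for $z_1$ only. In either case we have selected one or two pairs $(z,r)$ such that the disks $B_{5r}(z)$ are disjoint, each disk $B_r(z)$ contains a $t$-tip, and every $t$-tip lies in one of the disks $B_r(z)$.

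For each selected pair, let $Y$ be the union of those squares from Step 1 whose Euclidean distance from $\mcl K_t$ exceeds $r/(5A)$. Let $f\in\mcl F_{\mathbf z}$ be the sum of the corresponding functions $f_{z,r,Y}$. Its support is disjoint from $\mcl K_t$. By Lemma~\ref{lem-past}, the field $h+f$ has the same $t$-tips as $h$, and $U_{k-1}\cap V_{\mathbf z}$ occurs for $h+f$.

\step{Step 3: $S_k$ fails for $h+f$.} Let $F^f$ be the function $F$ for the field $h+f$. Since $f\le0$, we have $F^f\le F$. Let $(z,r)$ be a selected pair, let $\pi$ be its loop, and put $\Lambda=\Lambda_r(z)$. We claim that
\begin{equation}\label{eqn-shield}
F^f\le t+\Lambda/2\quad\text{on $\pi$.}
\end{equation}

The set $\mcl K_t$ is connected and meets $B_r(z)$. Since $S_{k-1}$ occurs, its Euclidean diameter is at least $\ell^{3b}$, which exceeds $10r$ for small $\delta$. So $\mcl K_t$ meets $\pi$, and the closed set
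\[
Z:=\{v\in\pi:\dist(v,\mcl K_t)\le r/(2A)\}
\]
is non-empty. For $v\in Z$, the set $\mcl K_t$ meets $B_{r/A}(v)$ and is not contained in $B_r(v)$. So it meets the loop $\pi_v$ of (G2), and hence $F(v)\le t+\Lambda/4$.

The squares have diameter less than $r/(7A)$, so $\pi\setminus Z\subset Y$. From any point of $\pi$, we can follow $\pi$ until it first reaches $Z$. By (G1), this arc has $D_{h+f}$-length at most $A\Lambda/(4A)=\Lambda/4$. This proves~\eqref{eqn-shield}.

Suppose now that a path $\wt P$ witnesses $S_k$ for $h+f$. It starts in $B_r(z)$ for some selected pair and ends outside $B_{5r}(z)$. So it crosses $\BB A_{r,2r}(z)$, where $f=0$, and then hits $\pi$ at some time $\tau$. Thus $F^f(\wt P(\tau))=\tau\geq t+\Lambda$, which contradicts~\eqref{eqn-shield}.

\step{Step 4: iteration.} We have shown that on $U_k\cap G$ there are $\mathbf z$ and $f\in\mcl F_{\mathbf z}$ such that $|(h,f)_\nabla|\le\lambda^{2/3}$ and the event $(U_{k-1}\setminus U_k)\cap V_{\mathbf z}$ occurs for $h+f$. Put $L=\exp(2\lambda^{2/3})$. By~\eqref{eqn-cm} and~\eqref{eqn-mult}, for small $\delta$,
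\[
\BB P[U_k\cap G]\le O(\lambda^2)\,e^{\lambda^{2/3}}\sum_{\mathbf z}\BB P\big[(U_{k-1}\setminus U_k)\cap V_{\mathbf z}\big]\le L\big(\BB P[U_{k-1}]-\BB P[U_k]\big).
\]
The left side is at least $\BB P[U_k]-\BB P[G^c]$. Rearranging gives
\[
\BB P[U_k]-\BB P[G^c]\le\frac L{L+1}\big(\BB P[U_{k-1}]-\BB P[G^c]\big).
\]
Hence $\BB P[U_n]\le\BB P[G^c]+\exp(-(n-1)/(L+1))$. Since $n$ is of order $\exp(\lambda^{3/4})$, the last term is superpolynomially small. \qed

\section{Nearby geodesics merge}\label{sec-merge}

In Section~\ref{sec-contract} we prove the contraction estimate and iterate it. In Section~\ref{sec-finite} we deduce that finitely many geodesics contain all $\ep$-cores, without any bound yet on their number.

\subsection{The contraction estimate}\label{sec-contract}

We call a geodesic $P$ \emph{$\kappa$-regular} if $\{e_P\le\alpha\}\subset\mcl T_\kappa(\alpha)$ for every $\alpha\in[0,\kappa]$. Such a geodesic lies in $\mcl T_\kappa(0)$, and by (E1) its segments are also $\kappa$-regular. We will see in Section~\ref{sec-finite} that, after rescaling, every interior segment of a geodesic is $\kappa$-regular for some $\kappa$.

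Define the constants
\[
p:=b(b+3)+1,\qquad K:=4bp+1,\qquad J:=3K+4 .
\]
In this subsection $\delta$ is dyadic, $\ell=\ell(\delta)$ is as in~\eqref{eqn-ell}, and
\[
\ep:=\delta^p,\qquad\eta:=\ep^{3b(b+3)+4b+1}.
\]
So for small $\delta$ the scales are ordered as $\eta\ll\ep\ll\delta\ll\ell$.

\begin{prop}\label{prop-contract}
Almost surely, for each $\kappa>0$ and all small enough dyadic $\delta$, the following holds. Let $P,P':[s,t]\to\BB C$ be $\kappa$-regular geodesics with $t-s\geq4J\ell$ and
\[
D(P(\tau),P'(\tau))\le\ep\quad\text{for all }\tau\in[s,s+J\ell]\cup[t-J\ell,t].
\]
Then there is $c\in[-2\ep,2\ep]$ such that
\[
D(P(\tau+c),P'(\tau))\le\ep^2\quad\text{for all }\tau\in[s+J\ell,t-J\ell].
\]
\end{prop}
\begin{proof}
Consider the following three conditions.
\begin{enumerate}[(R1)]
\item No two points of $\mcl G_\ep$ are joined by a $(\delta^b,12\ep)$-ladder of height $K$.
\item No two points of $\mcl G_\ep$ are joined by an $(\ep^{3b},9\eta)$-ladder of height $1$.
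\item $H_\delta(q,q',a,y)$ fails for all $q,q',y\in\mcl G_\eta$ and all $a\in(\eta\BB Z)\cap[-1,1]$.
\end{enumerate}
There are $O(\ep^{-4b})$ pairs of points in $\mcl G_\ep$. By Lemma~\ref{lem-ladder}, (R1) fails with probability $O(\delta^{K-4bp})=O(\delta)$, and (R2) fails with probability $O(\ep)$. By Proposition~\ref{prop-compete}, (R3) fails with superpolynomially small probability. So a.s.\ all three hold for all small dyadic $\delta$.

We also take $\delta$ small enough that~\eqref{eqn-holder} and Lemma~\ref{lem-net} apply at all scales below $\ell$, and that condition (ii) of Definition~\ref{def-ladder} is automatic. None of the requirements on $\delta$ will depend on $P$ or $P'$.

\step{Step 1: finding a segment of $P$ with stable ends.} For $j=1,\dots,K$, put
\[
s_j=s+3j\ell,\qquad t_j=t-3j\ell,\qquad x_j=P(s_j),\qquad y_j=P(t_j).
\]
Call $j$ \emph{unstable} if there is a point $w_j$ with
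\[
e_{x_j,y_j}(w_j)\le8\ep,\qquad\min\{D(x_j,w_j),D(y_j,w_j)\}\le2\ell,\qquad D(w_j,P)>2\delta .
\]
Suppose that every $j$ is unstable. We will build a ladder which violates (R1).

By Lemma~\ref{lem-net}(i), there are $x^\circ,y^\circ\in\mcl G_\ep$ within $D$-distance $\ep$ of $P(s)$ and $P(t)$. Let $Q_K$ be the path from $x^\circ$ to $y^\circ$ obtained by attaching geodesics to the two ends of $P$. For $j=1,\dots,K$, obtain $Q_{j-1}$ from $Q_K$ by replacing $P|_{[s_j,t_j]}$ with geodesics from $x_j$ to $w_j$ and from $w_j$ to $y_j$. Each of these paths has length at most $t-s+10\ep\le D(x^\circ,y^\circ)+12\ep$. By (E2) and regularity, they lie in $\mcl T_\kappa(12\ep)\subset\mcl T_\kappa(\delta^2)$.

Let $i\geq j$ and $v\in Q_i$. We claim that $D(w_j,v)>\delta$. This is clear if $D(v,P)\le\ep$. Otherwise $i<K$ and $e_{x_{i+1},y_{i+1}}(v)\le8\ep$, so
\[
D(x_j,v)\geq D(x_j,y_{i+1})-D(v,y_{i+1})\geq s_{i+1}-s_j-8\ep\geq3\ell-8\ep .
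\]
Likewise $D(y_j,v)\geq3\ell-8\ep$. Hence $D(w_j,v)\geq\ell-8\ep>\delta$, as claimed. By Lemma~\ref{lem-net}(ii), $|w_j-v|>\delta^b$. So we have a ladder as in (R1), a contradiction.

Fix an index $j$ which is not unstable. For the rest of the proof, write $x=x_j$, $y=y_j$ and $e=e_{x,y}$. Suppose that $e(w)\le8\ep$ and $D(x,w)\le2\ell$. Then $w$ is within distance $2\delta$ of some point $P(\tau)$. Comparing the distances of these two points to $x$ and to $y$ gives $|\tau-s_j-D(x,w)|\le3\delta$. Thus
\begin{equation}\label{eqn-stable}
D\big(w,P(s_j+D(x,w))\big)\le5\delta\quad\text{whenever $e(w)\le8\ep$ and $D(x,w)\le2\ell$.}
\end{equation}
The symmetric statement holds near $y$.

\step{Step 2: differences of distances are nearly constant.} Let
\[
W:=\{w:e(w)\le4\ep,\ D(x,w)\geq2\ell,\ D(y,w)\geq2\ell\}.
\]
Let $q,q'\in\mcl G_\eta$ be within $D$-distance $2\ep$ of $x$. We claim that the oscillation on $W$ of the function $g=D(q,\cdot)-D(q',\cdot)$ is at most $\eta$.

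If not, there are $w,w'\in W$ and $a\in\eta\BB Z$ with $g(w)<a<g(w')$. Note that $|a|\le D(q,q')\le4\ep$. In the language of Section~\ref{sec-compete}, $w$ is red and $w'$ is blue. Let $\Gamma$ be a red geodesic to $w$ and let $\Gamma'$ be a blue geodesic to $w'$. Their domains contain $[\ell^2/2,\ell]$. Extending them to $y$ by geodesics and applying (E2), we see that $e\le8\ep$ on both. In particular they lie in $B_{1/2}(0)$, by regularity. Both $D(x,\Gamma(\tau))$ and $D(x,\Gamma'(\tau))$ differ from $\tau$ by at most $6\ep$. So by~\eqref{eqn-stable},
\begin{equation}\label{eqn-follow}
\text{$\Gamma(\tau)$ and $\Gamma'(\tau)$ are within $D$-distance $6\delta$ of $P(s_j+\tau)$ for all $\tau\in[\ell^2/2,\ell]$.}
\end{equation}

This gives (H1) for $\Gamma$ and $\Gamma'$. Apply Lemma~\ref{lem-net}(ii) at a dyadic scale in $[\ell^2/4,\ell^2/2]$. It shows that points of $P$ whose times differ by $\ell^2$ are at Euclidean distance at least $(\ell^2/4)^b$. By~\eqref{eqn-follow} and~\eqref{eqn-holder}, for $\tau\in[\ell^2,\ell/2]$,
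\[
|\Gamma(\tau+\ell^2)-\Gamma(\tau)|\geq(\ell^2/4)^b-2(6\delta)^{1/b}\geq\ell^{3b},
\]
which is (H2). Finally, (H3) holds if the target is a point of $\mcl G_\eta$ within $D$-distance $\eta$ of $P(s_j+\ell)$. This contradicts (R3) and proves the claim. Reversing time gives the same statement with $y$ in place of $x$.

\step{Step 3: moving the endpoints to the coarse lattice.} Choose $x^*,y^*\in\mcl G_\ep\subset\mcl G_\eta$ within $D$-distance $\ep$ of $x$ and $y$, and put $e^*=e_{x^*,y^*}$. Let $\wt P$ be either $P$ or $P'$, and put $\wt x=\wt P(s_j)$ and $\wt y=\wt P(t_j)$. By hypothesis, these points are within distance $\ep$ of $x$ and $y$. By Lemma~\ref{lem-net}(i), each is within distance $\eta$ of a point of $\mcl G_\eta$. So Step 2 shows that
\begin{equation}\label{eqn-osc}
\text{$D(x^*,\cdot)-D(\wt x,\cdot)$ and $D(y^*,\cdot)-D(\wt y,\cdot)$ have oscillation at most $3\eta$ on $W$.}
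\end{equation}
Hence $e^*-e_{\wt x,\wt y}$ has oscillation at most $6\eta$ on $W$.

By (E2), the midpoint of a geodesic from $x^*$ to $y^*$ lies in $W$. At this point $e^*-e_{\wt x,\wt y}\le0$. Put $\tau_1=s_j+3\ell$ and $\tau_2=t_j-3\ell$. The segment $\wt P([\tau_1,\tau_2])$ also lies in $W$, and $e_{\wt x,\wt y}$ vanishes on it. Therefore
\begin{equation}\label{eqn-tiny}
e^*\le6\eta\quad\text{on }P([\tau_1,\tau_2])\cup P'([\tau_1,\tau_2]).
\end{equation}
The point of~\eqref{eqn-tiny} is that the error is of order $\eta$, although the endpoints were moved by $\ep$.

\step{Step 4: comparing the two geodesics.} Let $\Pi$ be the path which follows a geodesic from $x^*$ to $P(\tau_1)$, then $P|_{[\tau_1,\tau_2]}$, then a geodesic to $y^*$. By~\eqref{eqn-osc} with $\wt P=P$,
\[
D(x^*,P(\tau_1))+\tau_2-\tau_1\le D(x^*,P(\tau_2))+3\eta .
\]
Together with~\eqref{eqn-tiny}, this gives $\len(\Pi)\le D(x^*,y^*)+9\eta$.

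Let $I=[s_j+4\ell,t_j-4\ell]$ and $\tau\in I$. By~\eqref{eqn-tiny}, $P'(\tau)$ lies on a path from $x^*$ to $y^*$ of length at most $D(x^*,y^*)+6\eta$. By (R2), there is $v\in\Pi$ with $|v-P'(\tau)|<\ep^{3b}$. Both points belong to $\mcl T_\kappa(\delta^2)$, by (E2) and regularity, so $D(v,P'(\tau))\le\delta$.

Now $P'(\tau)$ is at distance at least $4\ell-\ep$ from $x$ and from $y$. The first and last pieces of $\Pi$ stay within distance $3\ell+2\ep$ of $x$ and $y$, respectively. So $v$ lies on the middle piece, that is, $v=P(\psi(\tau))$ for some $\psi(\tau)\in[\tau_1,\tau_2]$. In particular both points belong to $\mcl T_\kappa(0)$. We may therefore apply Lemma~\ref{lem-net}(ii) again, now at scale $\ep^3$, to get
\begin{equation}\label{eqn-cube}
D\big(P(\psi(\tau)),P'(\tau)\big)\le\ep^3 .
\end{equation}

It remains to replace $\psi$ by a translation. Measuring distances from $P(s_j)$ and $P'(s_j)$ gives $|\psi(\tau)-\tau|\le2\ep$. If $\tau,\tau'\in I$ and $|\tau-\tau'|\geq\ell$, then $\psi(\tau)-\psi(\tau')$ has the same sign as $\tau-\tau'$. By~\eqref{eqn-cube}, these two numbers then differ by at most $2\ep^3$. Every $\tau\in I$ is at distance at least $\ell$ from one of the endpoints of $I$. So $\psi(\tau)-\tau$ is within $4\ep^3$ of its value $c$ at the left endpoint. Thus $D(P(\tau+c),P'(\tau))\le5\ep^3\le\ep^2$ on $I$, and $I$ contains $[s+J\ell,t-J\ell]$.
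\end{proof}

\begin{cor}\label{cor-merge}
Almost surely, for all $\kappa,\omega>0$ there is $\ep>0$ with the following property. If $P,P':[s,t]\to\BB C$ are $\kappa$-regular geodesics with $t-s\geq2\omega$, and $D(P(\tau),P'(\tau))\le\ep$ for all $\tau\in[s,s+\omega]\cup[t-\omega,t]$, then $P'([s+\omega,t-\omega])\subset P$.
\end{cor}
\begin{proof}
For dyadic $\delta$ and $n\geq0$, put $\delta_n=\delta^{2^n}$. Choose $\delta$ small enough that Proposition~\ref{prop-contract} applies to every $\delta_n$, that $\sum_n\ell(\delta_n)\le2\ell(\delta)$, and that $4J\ell(\delta)\le\omega$. Let $\ep=\delta^p$.

Apply the proposition with $\delta_0,\delta_1,\dots$ in turn. After the application with $\delta_n$, shift the parametrization of $P$ and remove time $J\ell(\delta_n)$ from each end of the interval. At most $2J\ell(\delta)$ is removed from each end in total, so the interval always has length at least $4J\ell(\delta)$. We obtain a convergent sequence of total shifts $c_n$ such that $D(P(\tau+c_n),P'(\tau))\le\ep^{2^n}$ for all $\tau\in[s+\omega,t-\omega]$. Let $n\to\infty$.
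\end{proof}

\subsection{Finitely many geodesics contain all cores}\label{sec-finite}

\begin{prop}\label{prop-finite}
Almost surely, the following hold.
\begin{enumerate}[(i)]
\item For each geodesic $P:[0,T]\to\BB C$ and all $0<s<t<T$, the path $P|_{[s,t]}$ is the only geodesic from $P(s)$ to $P(t)$.
\item For all $R,\ep>0$ there are finitely many geodesics such that the $\ep$-core of each geodesic with endpoints in $B_R(0)$ is contained in one of them.
\end{enumerate}
\end{prop}
\begin{proof}
\noindent\textit{Step 1: reduction to regular geodesics.} It is enough to treat geodesics with endpoints in $B_R(0)$ for a fixed $R$. Apply (E3) to a loop of finite length which surrounds $B_R(0)$. By Lemma~\ref{lem-basic}(ii), there is then a random $L\in\BB N$ such that $\{e_P\le1\}\subset B_{L/2}(0)$ for all of these geodesics $P$.

Lemma~\ref{lem-net} and Corollary~\ref{cor-merge} hold a.s.\ for all of the fields $h(L\cdot)-h_L(0)$, $L\in\BB N$, simultaneously. The metric of such a field is a constant multiple of $D(L\cdot,L\cdot)$. Our two assertions are not affected by rescaling space or distances. So we may replace $R$ by $R/L$ and assume that there is $\kappa_0>0$ such that $\{e_P\le\kappa_0\}\subset B_{1/2}(0)$ for all geodesics $P$ with endpoints in $B_R(0)$.

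Let $P$ be such a geodesic, from $x_0$ to $y_0$. Let $\wt P$ be a segment of $P$ from $x$ to $y$, where $|x-x_0|\geq2\kappa$, $|y-y_0|\geq2\kappa$ and $\kappa\le\kappa_0$. Then $\wt P$ is $\kappa$-regular. Indeed, suppose that $e_{\wt P}(w)\le\alpha\le\kappa$. We can choose $x'\in\{x_0,x\}$ and $y'\in\{y_0,y\}$ outside $B_\kappa(w)$. By (E1), $w\in B_{1/2}(0)$ and $e_{x',y'}(w)\le\alpha$.

\step{Step 2: uniqueness.} Let $P'$ be obtained from $P$ by replacing $P|_{[s,t]}$ with any geodesic between the same two points. By Step 1, the restrictions of $P$ and $P'$ to $[s/2,(t+T)/2]$ are $\kappa$-regular for some $\kappa$. They agree near both ends. Corollary~\ref{cor-merge}, with $\omega$ small, gives $P'([s,t])\subset P$. Both paths are parametrized by the distance from $P(0)$, so $P'=P$.

\step{Step 3: finiteness.} Let $\kappa=\min\{\kappa_0,\ep/4\}$. By Step 1, if $P$ has a non-empty $\ep$-core, then its $\ep/2$-core is $\kappa$-regular. By~\eqref{eqn-holder}, there is $\omega>0$, not depending on $P$, such that the $\ep/2$-core extends beyond the $\ep$-core by length at least $2\omega$ at each end.

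By Lemma~\ref{lem-net}(i), $\mcl T_\kappa(0)$ is totally bounded for $D$. It consists of non-singular points, so it has finite diameter. The $\kappa$-regular geodesics are thus $1$-Lipschitz paths of bounded duration in a totally bounded space. Start them at time $0$ and extend them to be constant after they end. By the Arzel\`a--Ascoli theorem, they form a totally bounded family for the uniform $D$-distance.

Let $\ep_0\le\omega/2$ be as in Corollary~\ref{cor-merge} for $\kappa$ and $\omega$, and let $\Gamma_1,\dots,\Gamma_n$ be an $\ep_0$-net of this family. Let $\wt P:[0,\wt T]\to\BB C$ be the $\ep/2$-core of $P$, so that $\wt T\geq4\omega$. It is $\ep_0$-close to some $\Gamma_i$, whose length differs from $\wt T$ by at most $\omega$. The corollary, applied on their common interval of definition, gives $\wt P([2\omega,\wt T-2\omega])\subset\Gamma_i$. This segment contains the $\ep$-core of $P$.
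\end{proof}

We will use part (ii) in the following form.

\begin{lem}\label{lem-arcs}
Almost surely, for all $R,\ep>0$ there is a finite family $\mcl A$ of compact arcs, each of Euclidean diameter at most $\ep/4$, with the following property. If $P$ is a geodesic with endpoints in $B_R(0)$ and $w$ is in its $\ep$-core, then some arc of $\mcl A$ contains $w$ and is contained in $P$.
\end{lem}
\begin{proof}
Take the geodesics given by Proposition~\ref{prop-finite}(ii) for $\ep/2$, and cut each into finitely many arcs of diameter at most $\ep/4$. The $\ep/2$-core of $P$ is a segment of one of these geodesics. The point $w$ divides this segment into two parts, each of diameter at least $\ep/2$. So an arc of this geodesic which contains $w$ cannot reach either end of the segment.
\end{proof}

The disjoint pairs of arcs in $\mcl A$ are at Euclidean distances bounded below by a positive number. So if the $\ep$-cores of two geodesics as in the lemma contain points $w$ and $w'$ which are close enough, then the geodesics intersect within Euclidean distance $\ep/4$ of $w$.

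\section{Proofs of the main theorems}\label{sec-proofs}

In Section~\ref{sec-scales} we turn Lemma~\ref{lem-arcs} into an event for an annulus which has probability close to one, and apply Lemma~\ref{lem-iterate} to it. The theorems for general $\xi$ are deduced in Section~\ref{sec-all}, and Theorem~\ref{thm-sub} in Section~\ref{sec-sub}.

\subsection{Confluence at many scales}\label{sec-scales}

A \emph{local geodesic} for $(z,r)$ is a geodesic of the internal metric $D(\cdot,\cdot;\BB A_{r,9r}(z))$ which is contained in $\ol{\BB A_{2r,8r}(z)}$. Every $D$-geodesic contained in this closed annulus is a local geodesic. Cores of local geodesics are defined as before. For $A\in\BB N$, let $E_r(z;A)$ be the event that the following hold.
\begin{enumerate}[(C1)]
\item Some set of at most $A$ points meets every local geodesic which has a non-empty $r$-core.\footnote{By compactness, this holds if and only if for every $n$ some union of at most $A$ closed dyadic squares of side $2^{-n}$ meets all of these paths. So the event is measurable.}
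\item Any two local geodesics whose $r$-cores are within Euclidean distance $r/A$ of each other intersect.
\end{enumerate}
By locality and Weyl scaling, this event is determined by $h|_{\BB A_{r,9r}(z)}$ modulo additive constant. By~\eqref{eqn-scale}, its probability does not depend on $r$ or $z$.

\begin{lem}\label{lem-local}
$\BB P[E_r(z;A)]\to1$ as $A\to\infty$.
\end{lem}
\begin{proof}
Take $r=1$ and $z=0$. It suffices to show that a.s.\ the event occurs for some $A$. We will raise the field near the boundary of the annulus, so that cores of local geodesics become true geodesics.

First, the $1/2$-cores of local geodesics have uniformly bounded length. To see this, cover $\ol{\BB A_{2,8}(0)}$ by finitely many disks of radius $1/20$ with centers in it. For each disk, fix a loop of finite length around the concentric annulus with radii $1/10$ and $1/5$. By Proposition~\ref{prop-dist}, the union of these loops has finite diameter $L$ for $D(\cdot,\cdot;\BB A_{1,9}(0))$. A local geodesic hits this union both before and after its $1/2$-core. So the core has length at most $L$.

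Let $\phi\geq0$ be a smooth compactly supported function which vanishes on $\ol{\BB A_{2,8}(0)}$ and equals $1$ on $\BB A_{1,3/2}(0)\cup\BB A_{17/2,9}(0)$. Choose a random $m\in\BB N$ such that the $D_{h+m\phi}$-distance across each of these two annuli exceeds $L$. Then the $1/2$-core of every local geodesic is a $D_{h+m\phi}$-geodesic. Indeed, its length is unchanged, competing paths inside $\BB A_{1,9}(0)$ have not become shorter, and paths which leave $\BB A_{1,9}(0)$ have length greater than $L$.

By absolute continuity, Lemma~\ref{lem-arcs} holds a.s.\ for all of the fields $h+m\phi$, $m\in\BB N$. The $1$-core of a path is contained in the $1/2$-core of its $1/2$-core. So there is a finite family of compact arcs such that each point in the $1$-core of a local geodesic $P$ lies on an arc of the family which is contained in $P$. Choosing one point on each arc gives (C1) for large $A$. Condition (C2) holds once $1/A$ is less than the distance between any two disjoint arcs of the family.
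\end{proof}

An \emph{$r$-arm from $x$} is a geodesic which starts at $x$ and ends at its first hit of $\bdy B_r(x)$. A point of a geodesic is \emph{interior} if it is not an endpoint.

\begin{prop}\label{prop-arms}
For all $\zeta,M>0$ there is $A\in\BB N$ such that for each $R>0$, the following hold with probability $1-O(r^M)$ as $r\to0$.
\begin{enumerate}[(i)]
\item For each $z\in(r^{1+\zeta}\BB Z^2)\cap B_{R+1}(0)$ there is a set $X_z$ of at most $A$ points which contains an interior point of every $r$-arm from a point of $B_{r^{1+\zeta}}(z)$.
\item If $P$ is an $r$-arm from a point of $B_R(0)$ and $P'$ is a geodesic with $P\subset B_{r^{1+\zeta}}(P')$, then $P'$ contains an interior point of $P$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemmas~\ref{lem-local} and~\ref{lem-iterate} and a union bound, we can choose $A$ so that the following holds with probability $1-O(r^M)$. For each $z$ as in (i), the event $E_\rho(z;A)$ occurs for at least three radii $\rho\in\mcl R\cap[r^{1+\zeta/2},r^{1+\zeta/4}]$. Assume that this is the case and that $r$ is small.

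Let $P$ be an $r$-arm from a point of $B_{r^{1+\zeta}}(z)$ and let $\rho$ be one of the three radii. Then $P$ has a segment $\wt P\subset\ol{\BB A_{2\rho,8\rho}(z)}$ which joins the two boundary circles and consists of interior points of $P$. This segment is a local geodesic for $(z,\rho)$. Its $\rho$-core contains a point $w\in\bdy B_{5\rho}(z)$. So (i) follows from (C1).

For (ii), let $z$ be a lattice point nearest to the starting point of $P$. The three annuli $\BB A_{\rho,9\rho}(z)$ are disjoint, so we can choose $\rho$ so that its annulus contains neither endpoint of $P'$. Let $w'\in P'$ satisfy $|w-w'|<r^{1+\zeta}\le\rho/A$. Follow $P'$ from $w'$ in both directions until it reaches $\bdy B_{2\rho}(w')$. This gives a local geodesic whose $\rho$-core contains $w'$. By (C2), it intersects $\wt P$.
\end{proof}

\subsection{Results for all values of $\xi$}\label{sec-all}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
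Fix $M>0$. For (a), apply Proposition~\ref{prop-arms} with $r=\ep$ and $\zeta=u/5$. Let $X=\bigcup_zX_z$, so that $\#X=O(\ep^{-2-2\zeta})$. For each pair of points of $X$ which is joined by exactly one geodesic, put this geodesic in our collection. For small $\ep$ the collection has at most $\ep^{-4-u}$ members.

Let $P$ have endpoints in $B_R(0)$ and a non-empty $\ep$-core. The parts of $P$ before and after the core are $\ep$-arms from the endpoints of $P$. Each of them has an interior point in $X$. The segment of $P$ between these two points contains the core, and it belongs to the collection by Proposition~\ref{prop-finite}(i).

For (b), apply Proposition~\ref{prop-arms} with $r=\ep^{1-u}$ and $1+\zeta=1/(1-u)$. If the $r$-core of $P$ is non-empty, then $P'$ contains an interior point of each of the two $r$-arms at the ends of $P$. By Proposition~\ref{prop-finite}(i), $P'$ contains the segment of $P$ between these points.
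\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-every}]
Let $N$ be the number $A$ of Proposition~\ref{prop-arms} for $\zeta=M=1$. Almost surely, for each $R$, part (i) of that proposition holds for all small dyadic $r$. So there do not exist $N+1$ geodesics from a common point which are pairwise disjoint except at that point.

Two geodesics from $x$ can only meet at equal times. By Proposition~\ref{prop-finite}(i), if they meet at two interior times then they agree in between. So either they agree on an initial interval, in which case we say that they have the same \emph{germ}, or they are disjoint on some interval $(0,t]$. By the previous paragraph, there are at most $N$ germs at each point. Two geodesics with the same endpoints and the same germs at both ends coincide, again by Proposition~\ref{prop-finite}(i). This proves (c).

For (a), write $\Sigma=\bdy\mcl B_s^{y,\bullet}(x)$. By~\cite[Lemmas 3.1 and 3.4]{dg-conf}, the sets $\Sigma$ and $\mcl B_t(x)$ are Euclidean compact and $D(x,\cdot)=s$ on $\Sigma$. Hence $\dist(\mcl B_t(x),\Sigma)>0$. By Lemma~\ref{lem-basic}(iii), some loop in $\mcl B_{t/2}(x)$ separates a neighborhood of $x$ from $\Sigma$. If $P$ is a geodesic from $x$ to $\Sigma$, then $P|_{[t,s]}$ misses this loop, so $P(t)$ lies outside the neighborhood. Thus there is $\ep>0$ such that $P(t)$ is in the $\ep$-core of $P$ for every such $P$.

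By Lemma~\ref{lem-arcs}, $P(t)$ lies on an arc which is contained in $P$ and belongs to a fixed finite family. The function $D(x,\cdot)$ is injective on such an arc, so the arc determines $P(t)$. There are therefore finitely many possibilities for $P(t)$. By (c), there are finitely many possibilities for $P|_{[0,t]}$.

For (b), note that the finitely many restrictions to $[0,s/2]$ have at most $N$ germs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-interior}]
Part (a) is Proposition~\ref{prop-finite}(i). Suppose that (b) fails. Then there are geodesics $P_n$ which do not contain $P([s,t])$ and whose endpoints converge to $P(s')$ and $P(t')$ in the Euclidean sense. Each small loop around $P(s')$ or $P(t')$ from Lemma~\ref{lem-basic}(iii) is hit by $P_n$ for all large $n$. After passing to segments of the $P_n$, we may therefore assume that the endpoints converge with respect to $D$.

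Start each $P_n$ at time $s'$. By Lemma~\ref{lem-basic}(ii) and~\eqref{eqn-holder}, a subsequence converges uniformly in the Euclidean metric. By lower semicontinuity, the limit is $1$-Lipschitz for $D$, so it is a geodesic from $P(s')$ to $P(t')$. By (a), it equals $P|_{[s',t']}$.

Fix $\tau\in(s',s)$. For small $\ep$ and large $n$, the points $P(\tau)$ and $P_n(\tau)$ are in the $\ep$-cores of $P$ and $P_n$. By the remark after Lemma~\ref{lem-arcs}, for large $n$ in the subsequence, $P_n$ meets $P$ within distance $\ep/4$ of $P(\tau)$. If $\ep$ is small enough, the meeting point belongs to $P((s',s))$. In the same way $P_n$ meets $P((t,t'))$. By (a), $P_n$ contains $P([s,t])$, a contradiction.

Points of $\BB Q^2$ are a.s.\ non-singular, so (b) gives the covering statement. By Theorem~\ref{thm-every}(c), there are countably many geodesics between such points, and each is isometric to an interval. This gives the dimension.
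\end{proof}

\subsection{The subcritical phase}\label{sec-sub}

To prove Theorem~\ref{thm-sub}, we find near each end of $P$ a Euclidean scale $r$ at which $D$-distance $\ep$ corresponds to Euclidean distance less than $r^{1+\zeta}$. Then we apply Proposition~\ref{prop-arms}(ii).

\begin{proof}[Proof of Theorem~\ref{thm-sub}]
Here $Q>2$ and $D$ induces the Euclidean topology. Put $c=\xi(Q-2)/2$. Let $0<\zeta<\min\{1,c/2\}$ be a constant, to be chosen at the end. For dyadic $r$ and $w\in\BB C$, let $z_r(w)$ be a point of $\frac r{100}\BB Z^2$ nearest to $w$, and set
\[
\mathfrak s_r(w):=r^{\xi Q}e^{\xi h_r(z_r(w))}.
\]

\step{Step 1: regularity estimates.} There is $C=C(\xi)$ such that a.s., for all small dyadic $r$ and all $x\in B_{R+1}(0)$, the following hold.
\begin{enumerate}
\item $\mathfrak s_r(x)\le r^c$.
\item There are a loop around $\BB A_{3r,4r}(z_r(x))$ and a path across $\BB A_{r/2,7r}(z_r(x))$ whose total length is at most $r^{-\zeta}\mathfrak s_r(x)$.
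\item If $|w-x|\le r$, then $D(w,\bdy B_{r^{1+\zeta}}(w))\geq r^{C\sqrt\zeta}\,\mathfrak s_r(x)$.
\end{enumerate}
Each of these follows from a union bound over lattice points and the Borel--Cantelli lemma. For the first, use the Gaussian tail bound for $O(r^{-2})$ circle averages of variance $\log r^{-1}+O(1)$. For the second, use Proposition~\ref{prop-dist}.

For the third, let $r'$ be the largest dyadic number which is at most $r^{1+\zeta}$. Proposition~\ref{prop-dist}, applied to $\BB A_{r'/4,r'/2}(z_{r'}(w))$, bounds the distance below by $r^\zeta\mathfrak s_{r'}(w)$. There are $O(r^{-4})$ possible pairs $(z_r(x),z_{r'}(w))$. For each of them, $h_r(z_r(x))-h_{r'}(z_{r'}(w))$ is centered Gaussian with variance at most $\zeta\log r^{-1}+O(1)$. So it exceeds $4\sqrt\zeta\log r^{-1}$ with probability at most $r^{8+o(1)}$. This gives the third estimate.

By the Borel--Cantelli lemma, we may also assume that Proposition~\ref{prop-arms}(ii) holds, with $R+1$ in place of $R$, for all small dyadic $r$.

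Let $Y_r(x)$ be the union of the loop and the path in the second estimate. This set is connected and meets $Y_{r/2}(x)$. It also meets $Y_r(x')$ if $|x-x'|\le2r$. The sets $Y_r(x)$ shrink to $x$ as $r\to0$, and $D$ is continuous. So for $x,x'\in B_{R+1}(0)$ with $|x-x'|$ small,
\begin{equation}\label{eqn-chain}
D(x,x')\le\sum_{\text{dyadic }r\le|x-x'|}r^{-\zeta}\big(\mathfrak s_r(x)+\mathfrak s_r(x')\big).
\end{equation}

\step{Step 2: choosing the scale.} Let $P$ and $P'$ be as in the theorem. Let $P_0$ be the initial or the final segment of $P$ of length $\ep^{1-u}$, and let $x,x'$ be its endpoints. By~\eqref{eqn-holder}, $|x-x'|\to0$ as $\ep\to0$, uniformly in $P$. So~\eqref{eqn-chain} applies, and its left side is $\ep^{1-u}$.

By the first estimate, the terms of~\eqref{eqn-chain} with $r<\ep^{2/c}$ have sum $O(\ep)$. There are $O(\log\ep^{-1})$ other terms. So for small $\ep$, after possibly exchanging $x$ and $x'$, there is a dyadic $r\in[\ep^{2/c},|x-x'|]$ with $r^{-\zeta}\mathfrak s_r(x)\geq\ep^{1-u/2}$.

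Choose $\zeta$ so that $\frac2c(C\sqrt\zeta+\zeta)<u/2$. By the third estimate, whenever $|w-x|\le r$,
\[
D(w,\bdy B_{r^{1+\zeta}}(w))\geq r^{C\sqrt\zeta+\zeta}\ep^{1-u/2}>\ep .
\]
Since $r\le|x-x'|$, the segment $P_0$ contains an $r$-arm from $x$. By the last display and the hypothesis on $P'$, this arm lies in $B_{r^{1+\zeta}}(P')$. By Proposition~\ref{prop-arms}(ii), $P'$ contains an interior point of $P_0$.

Thus $P'$ meets both $P((0,\ep^{1-u}))$ and $P((T-\ep^{1-u},T))$. By Proposition~\ref{prop-finite}(i), it contains $P([\ep^{1-u},T-\ep^{1-u}])$.
\end{proof}

\end{document}
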